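\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\good}{\mathbf{1}_{\mathrm{good}}}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Spectral Gaps of Hurwitz Covers of Strata]{Large Genus Asymptotics for Spectral Gaps of Hurwitz Covers of Strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
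We study the spectral gap of the $\SL$-action on spaces of branched covers of translation surfaces, as the genus of the cover tends to $\infty$. Fix a stratum of Abelian differentials, any invariant probability measure on it, and a non-abelian finite simple group $G$. Consider the $G$-covers with $n$ branch points in which each nontrivial conjugacy class of $G$ occurs with positive frequency. We show that the new spectrum of the foliated Laplacian on this space lies in $\big[\frac14 - o(1), \infty\big)$ as $n$ tends to $\infty$. Thus the bound $\frac14$ from the conjectures of Selberg and Yoccoz holds asymptotically for these covers. Taking the base to be the space of tori gives explicit orbit closures, of unbounded genus and dimension, whose full spectral gap converges to the optimal value $\frac14$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Foliated Laplacian}

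Let $\mathcal{H}_1(m)$ be the stratum of area one Abelian differentials whose zeros have orders $m = (m_1, \ldots, m_k)$. We view its elements as translation surfaces, and we allow $m = (0)$, which gives the flat tori with a marked point. The group $\SL$ acts on $\mathcal{H}_1(m)$, and the diagonal matrices $g_t = \mathrm{diag}(e^t, e^{-t})$ define the \emph{Teichm\"uller flow}. This action preserves the Masur--Veech measure \cite{Masur,Veech}. Its other ergodic invariant probability measures are affine measures on orbit closures, by work of Eskin--Mirzakhani \cite{EM}.

Whenever $\SL$ preserves a probability measure, its Casimir element acts on the $\SO$-invariant functions in $L^2$ as a nonnegative operator, called the \emph{foliated Laplacian} (see \cite[Section 3.4]{AG}). The \emph{spectral gap} $\lambda_1$ is the bottom of its spectrum on functions of mean zero. A point $\frac{1 - u^2}{4}$ of the spectrum, with $0 < u < 1$, corresponds to a complementary series representation, and to correlations of the Teichm\"uller flow that decay like $e^{-(1-u)t}$ \cite{Ratner}. So the bound $\lambda_1 \ge \frac14$ says that the action on functions of mean zero is tempered.

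\subsection{Spectral Gaps in Families}

The volumes and Siegel--Veech constants of strata are well understood in large genus. Aggarwal \cite{A1,A2} found their asymptotics, starting from the enumeration of torus covers by Eskin--Okounkov \cite{EO}, and Chen--M\"oller--Sauvaget--Zagier \cite{CMSZ} gave a second proof through intersection theory. These constants are the leading terms in counting problems on flat surfaces. The known error estimates in such problems, and the rate of mixing, depend on the spectral gap, and much less is known about that quantity when the genus grows.

Avila--Gou\"ezel--Yoccoz \cite{AGY} proved that $\lambda_1 > 0$ for each component of a stratum, and Avila--Gou\"ezel \cite{AG} proved this for each affine measure. Neither result is uniform in the genus. In fact, Teichm\"uller curves can have arbitrarily small gap \cite{AG,EMc,MW}, so one has to choose a family.

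The model case is that of congruence covers of the modular surface. Selberg \cite{Selberg} proved $\lambda_1 \ge \frac{3}{16}$ for them and conjectured $\lambda_1 \ge \frac14$; Kim--Sarnak \cite{Kim} obtained $\frac{975}{4096}$. Yoccoz proposed the same bound $\frac14$ for the congruence covers of each stratum component; see \cite{Magee}. In that direction, Magee \cite{Magee} showed that the gap is at least a positive constant depending on the stratum, for all levels coprime to a fixed integer (see also \cite{MR}). This constant is not explicit.

Gaps tending to the optimal value are known for random regular graphs by Friedman \cite{Friedman}, for the new spectrum of random covers of cusped hyperbolic surfaces by Hide--Magee \cite{HM}, and for Weil--Petersson random surfaces by Anantharaman--Monk \cite{AM}. The theorem of Hide--Magee applies to covers of a closed $\SL$-orbit. We know of no previous bound close to $\frac14$ for covers of a stratum of genus at least two, with or without marked points.

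\subsection{Results}

In this paper we obtain such a bound for covers with non-abelian level structure. Fix a non-abelian finite simple group $G$. Let $\bn = (n_{\sC})$ be a vector of positive integers indexed by the nontrivial conjugacy classes $\sC$ of $G$, and set $n = \sum_{\sC} n_{\sC}$.

A \emph{configuration} on $Y \in \mathcal{H}_1(m)$ is a set $Z$ of $n$ regular points, of which $n_{\sC}$ are declared to have \emph{type} $\sC$. The \emph{Hurwitz cover} $\mathcal{X}_{\bn}$ is the space of triples $(Y, Z, X)$, where $X \to Y$ is a $G$-cover branched over $Z$ whose monodromy around each point lies in the type of that point. This is a finite cover of the space of pairs $(Y, Z)$, which is a stratum with $n$ additional marked points. The genus of the translation surface $X$ grows linearly in $n$.

Given an $\SL$-invariant probability measure $\nu$ on $\mathcal{H}_1(m)$, we obtain one on $\mathcal{X}_{\bn}$ by sampling $Y$ from $\nu$, then $Z$ uniformly, and then $X$ uniformly. Let $L^2_{\new} \subset L^2(\mathcal{X}_{\bn})$ be the orthogonal complement of the functions of $(Y, Z)$, and let $\lambda_{\new}(\nu, \bn)$ be the bottom of the spectrum of the foliated Laplacian on this subspace.

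\begin{thm}
\label{main}
Fix a stratum $\mathcal{H}_1(m)$, a non-abelian finite simple group $G$, and real numbers $\alpha, \varepsilon > 0$. There is an integer $n_0$ with the following property. If $n \ge n_0$ and $n_{\sC} \ge \alpha n$ for every $\sC$, then
\begin{equation*}
\lambda_{\new}(\nu, \bn) \ge \frac14 - \varepsilon
\end{equation*}
for every $\SL$-invariant probability measure $\nu$ on $\mathcal{H}_1(m)$.
\end{thm}

When the base is the space of tori, the remaining part of the spectrum is known, and we obtain the full spectral gap. Let $\mathcal{M}_{\bn}$ denote the locus of $G$-covers of flat tori with branching data $\bn$, scaled to have area one, with the measure induced by Haar measure on the space of tori.

\begin{cor}
\label{tori}
Fix $G$ and $\alpha$ as above. If $n$ tends to $\infty$ with $n_{\sC} \ge \alpha n$ for every $\sC$, then $\lambda_1(\mathcal{M}_{\bn})$ tends to $\frac14$. In particular, for each $\varepsilon > 0$ there is a constant $C_{\varepsilon}$ such that
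\begin{equation*}
\big| \langle \varphi \circ g_t, \psi \rangle \big| \le C_{\varepsilon} e^{-(1 - \varepsilon) t} \|\varphi\|_2 \|\psi\|_2
\end{equation*}
for all large $n$, all $t \ge 0$, and all $\SO$-invariant $\varphi, \psi \in L^2(\mathcal{M}_{\bn})$ of mean zero.
\end{cor}

\begin{rem}
For large $n$ the measure on $\mathcal{M}_{\bn}$ is therefore ergodic. It is the affine measure of an orbit closure of complex dimension $n + 1$. In contrast to the random models above, these spaces are explicit, and the bound holds for each of them.
\end{rem}

\begin{rem}
If $\alpha < |G|^{-1}$, then the hypothesis on $\bn$ holds for all but an exponentially small proportion of the $G$-covers branched over $n$ given points. It does exclude simply branched covers. We also emphasize that Theorem \ref{main} says nothing about the spectrum of the base. It does not decide whether the non-hyperelliptic components of strata have a gap that is uniform in the genus.
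\end{rem}

\subsection{Outline}

Cut $g_s Y$ into boundedly many rectangles, and list the branch points of each rectangle by height, together with their monodromies. For fixed $Y$, these lists form a finite Markov chain in the time $s$. One transition is an inverse riffle shuffle, as in Bayer--Diaconis \cite{BD}, in which cards conjugate one another as they cross. We must show that a transition of duration $\log q$ contracts new functions by about $q^{-1}$. We take $q$ as large as $n^{1/10}$, so that powers of $\log n$ can be ignored.

After the preliminaries in Section \ref{Preliminaries}, we define the chain in Section \ref{Chain} and decompose functions according to their degree, in the manner of Efron--Stein \cite{ES}. Section \ref{OneStep} treats the two ranges of degree. Functions of large degree are destroyed by the random exchanges of neighboring cards. Functions of small degree depend only on the monodromy along a few horizontal segments. We show that two such functions, one before and one after the shuffle, are exactly orthogonal unless some branch points are in special position. Estimating the probability of this in both directions of time gives the factor $q^{-1}$. In Section \ref{Proof} we iterate this estimate and integrate over $Y$.

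\section{Miscellaneous Preliminaries}
\label{Preliminaries}

In this section we fix notation and record the facts about finite groups and about recurrence that will be used later.

\subsection{Notation}

We fix the stratum, $G$, $\alpha$, and a number $\delta \in \big(0, \frac18\big)$. Positive constants $c$ and $C$ depend only on these data and may change between appearances; $C_n$ may also depend on $\bn$. We assume that $n$ is large and that $n_{\sC} \ge \alpha n$, and we set
\begin{equation*}
L = \big\lceil (\log n)^2 \big\rceil.
\end{equation*}
Thus $e^{-cL}$ is smaller than any fixed power of $n^{-1}$. Let $h_x = \big(\begin{smallmatrix} 1 & x \\ 0 & 1 \end{smallmatrix}\big)$, and let $r_{\theta}$ be the rotation by $\theta$. All rectangles have horizontal and vertical sides.

Let $\Sigma \subset Y$ be the set of zeros (or the marked point, if $m = (0)$). A \emph{connection} on $(Y, Z)$ is a homomorphism to $G$ from the groupoid of homotopy classes of paths in $Y \setminus Z$ with endpoints in $\Sigma$, which sends a clockwise loop around each point of $Z$ into its type. The image of a path is its \emph{holonomy}. The $G$-covers are the orbits of the group $G^{\Sigma}$ on connections. So $L^2_{\new}$ consists of the functions of $Y$, $Z$, and a connection that are $G^{\Sigma}$-invariant and have mean zero over the connections for each $(Y, Z)$. We call such functions \emph{new}. They are in particular unchanged when all holonomies are conjugated by one element of $G$.

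\subsection{Tuples in \texorpdfstring{$G$}{G}}

A collection of conjugacy classes, or of points with types, is \emph{rich} if every nontrivial class occurs in it.

\begin{lem}
\label{rich}
The convolution of the uniform measures on a rich collection of classes is the uniform measure on $G$.
\end{lem}

\begin{proof}
Its Fourier coefficient at an irreducible character $\chi$ is $\prod_{\sC} \chi(\sC) / \chi(1)$. If $\chi$ is nontrivial then $\chi(1) > 1$, since $G$ is perfect, and so $\chi$ vanishes on some class by Burnside's theorem.
\end{proof}

The braid group acts on tuples $(\rho_1, \ldots, \rho_N)$ of nontrivial elements of $G$. Its generator $\sigma_i$ replaces $(\rho_i, \rho_{i+1})$ with $(\rho_{i+1}, \rho_{i+1} \rho_i \rho_{i+1}^{-1})$. This preserves the product $\rho_N \cdots \rho_1$ and the multiplicity of each class.

\begin{prop}[\cite{FV,Kun,Wood}]
\label{CP}
There is an integer $b = b(G) \ge 1$ such that the braid group acts transitively on the tuples with a given product and given multiplicities, provided that every multiplicity is at least $b$.
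\end{prop}

This is the Conway--Parker theorem \cite[Appendix]{FV}, in the form for arbitrary products due to Ellenberg--Venkatesh--Westerland and Wood \cite{Wood}. That theorem classifies the orbits of generating tuples with large multiplicities by their product, their multiplicities, and a lifting invariant. A rich tuple generates $G$, by Jordan's theorem. When all classes occur, the lifting invariant lies in a torsor for the quotient of $H_2(G, \mathbb{Z})$ by the classes of commuting pairs. This quotient is the Bogomolov multiplier, which vanishes for finite simple groups by Kunyavski\u{\i} \cite{Kun}.

We need a quantitative version. We view $\sigma_i$ as a unitary operator, and write $\re \sigma_i = \frac12 (\sigma_i + \sigma_i^{-1})$.

\begin{lem}
\label{poincare}
Let $N$ be large, and consider the uniform measure on the $N$-tuples with a given product and given multiplicities, all at least $b$. Let $E$ be the conditional expectation given the sequence of classes of the entries, and let $\mathfrak{D} = \sum_{i < N} (1 - \re \sigma_i)$. Then $1 - E \le N^C \mathfrak{D}$.
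\end{lem}

\begin{proof}
Let $r$ be $b$ times the number of nontrivial classes. For a set $Q$ of $r + 1$ positions, let $\chi_Q$ be the indicator that each class occurs at least $b$ times in these positions. Let $E_Q$ be the conditional expectation given the sequence of classes and the entries outside of $Q$.

There is a braid $\beta$ of length at most $(r+1) N$ that moves the entries in $Q$ to the first $r + 1$ positions, conjugating them but not the other entries. By Proposition \ref{CP}, each fiber of $E_Q$ on which $\chi_Q = 1$ lies in one orbit of the group generated by the $\beta^{-1} \sigma_i \beta$ with $i \le r$. These orbits have at most $|G|^{r+1}$ elements, so
\begin{equation}
\label{local}
\big\| \chi_Q (1 - E_Q) f \big\|^2 \le C \sum_{i \le r} \big\| f - f \circ \beta^{-1} \sigma_i \beta \big\|^2 \le C N^2 \langle \mathfrak{D} f, f \rangle.
\end{equation}

Now fix the sequence of classes, and choose a set $Q_0$ of $r$ positions containing each class $b$ times. By Lemma \ref{rich}, the entries outside of $Q_0$ are independent and uniform in their classes. Hence the projections $E_{Q_0 \cup \{i\}}$ with $i \notin Q_0$ commute, and their product is $E$. This gives $1 - E \le \sum_i (1 - E_{Q_0 \cup \{i\}})$. The lemma follows by summing \eqref{local} over the at most $N^{r+1}$ sets $Q$.
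\end{proof}

\subsection{Rectangle Decompositions}

\begin{definition}
A \emph{decomposition} of $Y$ is a pair $(I, J)$ of the following kind. The set $I$ consists of an initial segment of every vertical separatrix, and $J$ consists of an initial segment of every horizontal one. Parallel segments meet only at their initial points. The free endpoints of each of $I$ and $J$ are interior points of the other. The complement of $I \cup J$ is a union of open rectangles. The points of $I \cap J$ cut $I$ and $J$ into \emph{edges}.

The surface $Y$ is \emph{$A$-tame} if it has a decomposition in which $I$ and $J$ have length at most $A$, each edge has length at least $A^{-1}$, and each vertical segment of length $A$ avoiding $\Sigma$ crosses every rectangle from bottom to top.
\end{definition}

\begin{lem}
\label{open}
If $Y$ has no horizontal or vertical saddle connection, then all surfaces in some neighborhood of $Y$ are $A$-tame for some $A$.
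\end{lem}

\begin{proof}
The vertical flow on $Y$ is minimal. Draw horizontal separatrices of length one, and draw the vertical ones until they have met each of these. Shorten each horizontal segment to its last intersection with the vertical ones, obtaining $J$. Extend each vertical segment to its next intersection with $J$, obtaining $I$. The complementary regions have boundary angles $\frac{\pi}{2}$ or $\pi$, and none of them is an annulus, so they are rectangles. This decomposition persists on nearby surfaces.

By minimality, every sufficiently long vertical segment in $Y \setminus \Sigma$ crosses the middle third of each rectangle. A limit of vertical segments on surfaces tending to $Y$ meets $\Sigma$ at most once. So the crossing property also persists, after the required length is tripled.
\end{proof}

We will use the following recurrence estimate of Eskin--Masur \cite{EMa} and Athreya \cite{Athreya}; see also \cite[Section 6]{AG}.

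\begin{prop}[\cite{Athreya,EMa}]
\label{margulis}
Let $\mathcal{B} \subset \SL$ be compact. There is a constant $M \ge 1$ such that, for every $T > 0$, there are a continuous proper function $V : \mathcal{H}_1(m) \to [1, \infty)$ and a number $B > 0$ satisfying
\begin{equation*}
\frac{1}{2\pi} \int_0^{2\pi} V(g_T r_{\theta} Y) \, d\theta \le M e^{-(1 - \delta/2) T} V(Y) + B, \qquad V(gY) \le M V(Y) \quad \text{for } g \in \mathcal{B}.
\end{equation*}
\end{prop}

Given $A$, $T$, and $Y$, a \emph{tame time} is a multiple $s$ of $T$ for which $g_s Y$ is $A$-tame. Let $U(s, s')$ be $T$ times the number of multiples of $T$ in the interval $(s, s')$ that are not tame.

\begin{lem}
\label{recurrence}
There are $A$ and $T$, depending only on the stratum and $\delta$, such that for every compact $K_0 \subset \mathcal{H}_1(m)$ and every $\SL$-invariant probability measure $\nu$,
\begin{equation*}
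\sup_{t \ge 0} \; e^{-\delta t} \int_{K_0} e^{(1 - \delta) U(0, t)} \, d\nu(Y) < \infty.
\end{equation*}
\end{lem}

\begin{proof}
Each $h_x$ with $|x| \le 1$ is a bounded lower triangular matrix times a rotation, and conjugation by $g_T$ keeps the former bounded. So, for suitable $\mathcal{B}$ and after enlarging $M$ and $B$, Proposition \ref{margulis} also holds for the average of $V(g_T h_x Y)$ over $x \in [-1, 1]$, and $V(h_x Y) \le M V(Y)$ for such $x$. Choose $T$ so that $e^{2T}$ is an integer and $3M \le e^{\delta T / 2}$. Set $a = e^{-(1 - \delta) T}$ and $W = V + B/a$. The average of $W(g_T h_x Y)$ is at most $a V(Y) + 2B/a$. This is always at most $3 W(Y)$, and it is at most $3 a W(Y)$ if $V(Y) > B / a^2$.

Let $x$ be uniform in $[-1, 1]$. Divide $[-1, 1]$ into $e^{2iT}$ equal intervals, let $x_i$ be the center of the one containing $x$, and set $Y_i = g_{iT} h_{x_i} Y$. Let $\chi_i$ be the indicator that $V(Y_i) > B / a^2$. Given $x_i$, we have $g_{iT} h_x Y = h_{x'} Y_i$ with $x'$ uniform in $[-1, 1]$. Therefore $\E\big[ W(Y_{i+1}) \mid x_i \big] \le 3 M a^{\chi_i} W(Y_i)$, and iterating gives
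\begin{equation}
\label{moment}
\E\Big[ \prod_{0 \le i \le t/T} a^{-\chi_i} \Big] \le C e^{\delta t / 2} W(Y).
\end{equation}
If $g_{iT} h_x Y$ lies outside of the compact set $K = \{V \le M B / a^2\}$, then $\chi_i = 1$.

Let $K_R$ be the set of $Y$ such that, for every integer $0 \le j \le R$, a proportion of at least $\delta / 4$ of the integers $i$ in each of $[0, j]$ and $[-j, 0]$ satisfies $g_{iT} Y \in K$. These sets are compact and decreasing. A surface in their intersection returns to $K$ infinitely often in both directions, so it has no horizontal or vertical saddle connection. By Lemma \ref{open} and compactness, there are $R$ and $A$ such that every surface in $K_R$ is $A$-tame.

Thus, along any orbit, the indices $i$ for which $iT$ is not tame are covered by intervals of at most $R + 1$ integers, in each of which the visits to $K$ have proportion less than $\delta / 4$. Passing to a subcover of multiplicity two, we obtain
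\begin{equation*}
U(0, t) \le T \cdot \#\{0 \le i \le t/T : g_{iT} Y \notin K\} + \frac{\delta t}{2} + C.
\end{equation*}
Apply this to $h_x Y$, use \eqref{moment}, and integrate over $Y \in h_{[-1, 1]} K_0$. The lemma follows from the invariance of $\nu$ under $h_x$.
\end{proof}

We fix these $A$ and $T$ for the rest of the paper, and set $D = \log(4A^2)$.

\section{The Markov Chain}
\label{Chain}

In this section and the next we fix $Y$, and we work with a uniformly random configuration $Z$ and connection on $Y$. For each tame time $s$, we fix a decomposition of $g_s Y$ as in the definition of tameness and pull it back to $Y$. Its rectangles have widths comparable to $e^{-s}$ and heights comparable to $e^s$.

\subsection{States}
\label{States}

Let $(I, J)$ be the decomposition at time $s$. List the points of $Z$ in each rectangle by increasing height. The resulting sequences of types form the \emph{word} of $Z$. The configurations with a given word form a convex set, so the connections over any two of them are canonically identified. The \emph{state} at time $s$ is the word together with the connection. Given the state, the horizontal coordinates of the points in their rectangles are independent and uniform. They are also independent of the heights, which in each rectangle are the order statistics of uniform variables.

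A path with endpoints on $I$ has a holonomy, since $I$ joins these endpoints to $\Sigma$. A \emph{rung} is a horizontal segment crossing a rectangle from left to right, midway between two consecutive points of its list. If $u$ and $u'$ are the holonomies of the rungs (or sides) just below and just above a point, then the \emph{label} of that point is $u' u^{-1}$; it lies in the type of the point. The state is determined by the lists of labels and the holonomies of the edges of $J$. If two consecutive points exchange their heights by moving vertically, then the labels change by $\sigma_i$ or $\sigma_i^{-1}$, according to which point is on the left.

The following formula is standard in two-dimensional gauge theory; see L\'evy \cite{Levy} for its use with random branched covers.

\begin{lem}
\label{faces}
Fix $Z$, and subdivide the rectangles by finitely many horizontal segments crossing them. For each resulting face $F$, let $\mu_F$ be the convolution of the uniform measures on the types of the points in $F$. The joint law of the holonomies of the added segments and of the edges of $J$ is proportional to $\prod_F \mu_F(u_{\partial F})$, where $u_{\partial F}$ is the clockwise holonomy around $F$. If $F$ is rich, then its factor is constant.
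\end{lem}

\begin{proof}
Each component of $I$ is a tree containing one point of $\Sigma$, so the horizontal edges freely generate the groupoid of the graph. The number of ways to extend given holonomies over $F$ is the number of tuples of the prescribed types with product $u_{\partial F}$. The last statement is Lemma \ref{rich}.
\end{proof}

Let $s' \ge s + D$ be another tame time, with decomposition $(I', J')$. Then $I \subset I'$ and $J' \subset J$. We refer to objects at time $s$ as \emph{input} and to those at time $s'$ as \emph{output}. The endpoints of $I'$ lie on $J$, and those of $J$ lie on $I'$. So the components of $Y \setminus (I' \cup J)$, which we call \emph{strips}, have full height in an input rectangle and full width in an output rectangle. Each strip occupies at most a quarter of its input rectangle.

Let $\mathcal{A}_s^-$ be the $\sigma$-algebra generated by the state and the heights at time $s$. Let $\mathcal{A}_s^+$ be the one generated by the state and the horizontal coordinates. These are conditionally independent given the state. Moving points horizontally in their output rectangles keeps them in their strips, so $\mathcal{A}_s^- \subseteq \mathcal{A}_{s'}^-$. The same is true of vertical motions in input rectangles that preserve the order, so $\mathcal{A}_{s'}^+ \subseteq \mathcal{A}_s^+$.

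It follows that the states at any $D$-separated sequence of tame times form a Markov chain. For a function $h$ of the input state, let $P_{s, s'} h$ be its conditional expectation given the output state. This operator takes new functions to new functions, and \emph{all operator norms below are taken on new functions}. We have $P_{s, s''} = P_{s', s''} P_{s, s'}$, and we set $P_{s,s} = 1$. If $\varphi$ and $\psi$ are new, and are measurable with respect to $\mathcal{A}_s^-$ and $\mathcal{A}_{s'}^+$ respectively, then
\begin{equation}
\label{covariance}
\big| \langle \varphi, \psi \rangle \big| \le \|P_{s, s'}\| \, \|\varphi\| \, \|\psi\|.
\end{equation}

\subsection{Good Words and Degree}

Divide each list of at least $L$ points into \emph{cells} of between $L$ and $2L$ consecutive points, by a rule depending only on its length. A rung separating two cells is a \emph{wall}. A word, or a state, is \emph{good} if each rectangle contains at least $c_0 n$ points and each cell contains every type at least $b$ times. The constant $c_0 > 0$ is fixed by the next lemma.

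\begin{lem}
\label{goodlikely}
If $c_0$ is small enough and $e^{s' - s} \ge n^2$, then, given any input state, the output state is good with probability at least $1 - e^{-cL}$.
\end{lem}

\begin{proof}
Apply $g_s$ to assume $s = 0$, and set $q = e^{s'}$. Condition also on the input heights, so that the points choose their strips independently. Consider a piece of an output rectangle with full width and height $H \ge q / n$. By tameness, it contains at least $cH$ strips of each input rectangle and meets at most $CH$ strips. So each point lies in it with probability between $cH / q$ and $CH / q$.

Partition the output rectangles into pieces of height between $c_1 L q / n$ and $2 c_1 L q / n$, with $c_1$ small. By the Chernoff bound, with probability at least $1 - C n e^{-cL}$, every piece contains at least $cL$ points of each type and at most $L / 3$ points in all. On this event each output rectangle has at least $cn$ points, and each cell contains all points of some piece.
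\end{proof}

For a wall $e$, let $E_e$ be the conditional expectation that resamples the labels in the two cells adjacent to $e$. It keeps fixed the word, the product of these labels, all other labels, and the holonomies of the edges of $J$.

Fix a good word. By Lemma \ref{faces}, the holonomies of the walls and of the edges of $J$ are independent and uniform. Given these, the labels in different cells are independent, and their law in a cell depends only on the holonomy around that cell. Hence the projections $E_e$ commute, and each function has an orthogonal decomposition
\begin{equation}
\label{hoeffding}
h = \sum_S h_S, \qquad h_S = \prod_{e \in S} (1 - E_e) \prod_{e \notin S} E_e \, h,
\end{equation}
indexed by sets $S$ of walls. The term $h_S$ depends only on the holonomies of the edges of $J$ and of the walls in $S$, and on the labels in the cells adjacent to these walls. If $h$ is new, then so is each $h_S$. We call $|S|$ the \emph{degree} of this term.

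Let $d = L^{C_0}$, where $C_0$ is a large integer. Let $\Pi$ be the projection that vanishes over words that are not good, and that retains the terms of degree at most $d$ over good words. The following two estimates are the core of the paper.

\begin{prop}
\label{large}
If $C_0$ is large enough, then $\big\| P_{s, s'} (\good - \Pi) \big\| \le 2 e^{-L}$ whenever $s' \ge s + D$.
\end{prop}

\begin{prop}
\label{small}
If $D \le s' - s \le \frac{1}{10} \log n$, then $\| \Pi P_{s, s'} \Pi \| \le L^C e^{-(s' - s)}$.
\end{prop}

\section{Estimating One Transition}
\label{OneStep}

In this section we prove Proposition \ref{large} and Proposition \ref{small}. We abbreviate $P = P_{s, s'}$.

\subsection{The Case of Large Degree}

The argument here is in the spirit of the detectability lemma \cite{AALV}.

\begin{proof}[Proof of Proposition \ref{large}]
The output state is a function of the input state and of the strips chosen by the points. For two consecutive positions $i$ and $i + 1$ of an input list, let $\tau_i$ exchange the heights of the two points if they lie in different strips, and let it act trivially otherwise. This is a measure preserving involution that fixes the output state.

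The involutions attached to a family of disjoint pairs commute. The product of the corresponding $\frac12(1 + \tau_i)$ is therefore an orthogonal projection, whose range contains all functions of the output state. Averaging over the independent choices of strips, we obtain for any function $h$ of the input state that
\begin{equation}
\label{matching}
\|Ph\|^2 \le \Big\langle h, \prod_i \frac{1 + \tau_i}{2} \, h \Big\rangle = \Big\langle h, \prod_i \big( 1 - \beta_i (1 - \re \sigma_i) \big) h \Big\rangle.
\end{equation}
Here $2\beta_i \in \big[\frac34, 1\big]$ is the probability that the two points choose different strips; it depends only on the rectangle. Each factor on the right side lies between $0$ and $1$.

All of these operators preserve the lengths of the lists, so we may fix them. Number the walls in each rectangle consecutively, and let $\mathcal{W}$ be either the set of odd walls or the set of even walls. The double cells adjacent to the walls $e \in \mathcal{W}$ are disjoint. Choose one consecutive pair in each of them, independently and uniformly, and average \eqref{matching} over this choice. Let $\chi_e$ be the indicator that the double cell of $e$ contains each type at least $b$ times. By Lemma \ref{poincare}, the averaged factor for $e$ lies between $0$ and $1 - L^{-C} \chi_e (1 - E_e)$. Operators attached to disjoint double cells commute, so
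\begin{equation*}
\|Ph\|^2 \le \Big\langle h, \prod_{e \in \mathcal{W}} \big( 1 - L^{-C} \chi_e (1 - E_e) \big) h \Big\rangle.
\end{equation*}
Suppose that $h$ is supported on good words, and that all of its terms in \eqref{hoeffding} satisfy $|S \cap \mathcal{W}| \ge d / 2$. Then the right side is at most $\exp(-L^{-C} d / 2) \|h\|^2$, which is at most $e^{-2L} \|h\|^2$ for large $C_0$. Every function in the range of $\good - \Pi$ is an orthogonal sum of two such functions, one for each choice of $\mathcal{W}$.
\end{proof}

\subsection{An Orthogonality Criterion}
\label{Criterion}

We now prepare for the proof of Proposition \ref{small}. Apply $g_s$ to assume $s = 0$, and set
\begin{equation*}
q = e^{s'}, \qquad d_1 = 5dL, \qquad \kappa = (d_1 L)^{11}.
\end{equation*}
Since $\kappa \le L^C$, we may assume that $\kappa \le q \le n^{1/10}$. The input rectangles have sides comparable to $1$. The output rectangles have widths comparable to $q^{-1}$ and heights comparable to $q$.

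Call $Z$ \emph{regular} if, for every rectangle $R$ contained in an input rectangle,
\begin{equation}
\label{regular}
|Z \cap R| \le C \big( n \operatorname{area}(R) + L^4 \big), \qquad \text{and} \qquad Z \cap R \text{ is rich if } \operatorname{area}(R) \ge L^4 / n.
\end{equation}

\begin{lem}
\label{regularlikely}
Given any good input word, $Z$ is regular with probability at least $1 - e^{-2L}$.
\end{lem}

\begin{proof}
After changing the area thresholds by a factor of two, it suffices to treat the polynomially many rectangles with corners on a grid of mesh $n^{-2}$. If types are ignored, then the points in an input rectangle are independent and uniform, so the first condition follows from the Chernoff bound. Next suppose that $R$ has width $w$ and height $H$, with $wH \ge L^4 / (2n)$. Except with probability $e^{-cL^4}$, at least $cnH$ points of the list have their heights in the range of $R$. Since the word is good, these include at least $cnH / L$ points of each type. Each of them lies in $R$ independently with probability at least $cw$. So a given type is missed with probability at most $e^{-cL^3}$.
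\end{proof}

Fix a regular $Z$ with good input and output words. Fix also a set $S$ of input walls and a set $S'$ of output walls, each of size at most $d$.

\smallskip

\emph{Special points and lines.} Declare the points in the cells adjacent to walls of $S$ to be \emph{special}. Then declare special every maximal run of fewer than $d_1 L^5$ remaining points in a list. The \emph{lines} are the edges of $J$ and the input rungs adjacent to special points. There are at most $C d_1^2 L^5$ special points and lines, and $h_S$ is a function of the holonomies of the lines.

The lines cut the input rectangles into \emph{slots} of two kinds. A \emph{thin} slot contains exactly one point, which is special; by \eqref{regular} its height is at most $CL^4 / n$. A \emph{thick} slot contains at least $d_1 L^5$ points, none of them special; its height is at least $c d_1 L^5 / n$.

\smallskip

\emph{Bands.} Set $\theta = L^5 q / n$. Choose $0 < \theta_1 \le C d_1^2 L^5 \theta$ so that no line lies at a distance in $[\theta_1, \theta_1 + 3\theta]$ from the top or bottom of its rectangle. For each edge of $J$, take the rectangle formed by the points within vertical distance $\theta_1 + \theta$ of it. Group the lines not covered in this way into maximal families, each in one input rectangle, in which consecutive lines are at most $3\theta$ apart. For each family, take the rectangle it spans, extended by $\theta$ above and below. We call all of these rectangles \emph{bands}.

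The bands have disjoint interiors, widths comparable to $1$, and heights at most
\begin{equation}
\label{height}
C d_1^2 L^{10} q / n.
\end{equation}
They cover the lines, and each special point lies between two lines of one band. Each band has margins of height $\theta$ at its top and bottom that contain no lines. Its vertical sides lie in $I'$, because they lie on $I$ or on short extensions of $I$. The special points, lines, and bands are determined by the input word, the set $S$, and the input heights.

\smallskip

\emph{Columns.} The segments of $I'$ that cross a band from bottom to top cut it into \emph{columns}, of widths comparable to $q^{-1}$. A segment of $I'$ can end inside of a band only on $J'$, and the free endpoints of $J'$ lie on segments that do cross. So a column whose interior misses $J'$ is a piece of full width of an output rectangle, while any other column lies directly above and below a part of $J'$.

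Mark the output rungs that border a point in a cell adjacent to a wall of $S'$. There are at most $d_1$ of them. For any function $f$ of the output state, $f_{S'}$ depends only on the holonomies of the marked rungs and of the edges of $J'$. A column is \emph{touched} if its interior meets $J'$ or a marked rung, and it is \emph{free} otherwise. There are at most $Cd_1$ touched columns. A \emph{touched run} is a maximal sequence of adjacent touched columns in a band.

\smallskip

Let $\langle \cdot, \cdot \rangle_Z$ denote the inner product over the connections on $(Y, Z)$.

\begin{lem}
\label{orthogonal}
Assume the following two conditions.
\begin{enumerate}
\item[(a)] At most one special point lies within distance $\kappa / q$ of a vertical side of its band.
\item[(b)] If two special points $p$ and $p'$ lie in one touched run, and their heights differ by $\eta$, then no other special point of their band, and no vertical side of it, lies within horizontal distance $\kappa / (n\eta)$ of $p$.
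\end{enumerate}
Then $\langle h_S, f_{S'} \rangle_Z = 0$, for every new function $h$ of the input state and every function $f$ of the output state.
\end{lem}

\begin{proof}
Number the lines of a band $0, 1, \ldots, r$ from the bottom. The holonomies of their parts in a column, defined using $I'$, form a vector $u = \big( u(0), \ldots, u(r) \big) \in G^{r+1}$. Let $W$ be the coordinatewise product of these vectors over the columns of the band, from left to right. Then $h_S$ is a function of the vectors $W$ of all bands. Let $\mathcal{F}$ be the $\sigma$-algebra generated by the holonomies of the marked rungs and of the edges of $J'$, and by the vectors of the touched columns. Since $f_{S'}$ is $\mathcal{F}$-measurable and $h_S$ has mean zero, it suffices to show that $\E[h_S \mid \mathcal{F}]$ is constant.

\smallskip

\emph{Step 1: Free columns.} Apply Lemma \ref{faces} to the output decomposition, subdivided by the marked rungs and the lines. The margins of a free column have area at least $cL^5 / n$, so the faces containing them are rich. Hence the vectors of the free columns are independent of each other and of $\mathcal{F}$, and each has law proportional to
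\begin{equation}
\label{walk}
\prod_{i = 1}^r \mu_i \big( u(i) u(i-1)^{-1} \big).
\end{equation}
Here $\mu_i$ is the convolution of the types of the points of the column between lines $i - 1$ and $i$. In other words, $u(0)$ is uniform, and the \emph{left increments} $u(i) u(i-1)^{-1}$ are independent of it and of each other, with conjugation invariant laws. The same holds for the right increments $u(i-1)^{-1} u(i)$. The $i$-th left increment of a product $uv$ equals
\begin{equation}
\label{increment}
\big( u(i) u(i-1)^{-1} \big) \cdot u(i-1) \big( v(i) v(i-1)^{-1} \big) u(i-1)^{-1}.
\end{equation}
So the product over adjacent free columns again has a law of the form \eqref{walk}, with $\mu_i$ formed from the points of all of these columns.

Each band contains a sequence of adjacent free columns of total width at least $c / d_1$. Write $W = W_- W_0 W_+$, where $W_0$ is the product over this sequence. Each thick slot meets the sequence in area at least $cL^5 / n$, so its factor in the law of $W_0$ is constant. Let $\mathcal{K} \subseteq G^{r+1}$ be the subgroup of vectors satisfying $u(i) = u(i-1)$ across each thin slot. Then $W_0$ is independent of $W_-$, $W_+$, and $\mathcal{F}$, and its law is invariant under left and right multiplication by $\mathcal{K}$.

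The coset $W_- \mathcal{K}$ is determined by the left increments of $W_-$ across the thin slots. Such an increment is trivial unless the point of the slot lies in a column of $W_-$; in that case we call it the \emph{value} of the point. Likewise, $\mathcal{K} W_+$ is determined by the right increments of $W_+$ across thin slots, which define the values of the special points in $W_+$. Thus, given $\mathcal{F}$, the law of $W$ is determined by the joint law of the values.

\smallskip

\emph{Step 2: The values.} By \eqref{height}, the distance $\kappa / (n\eta)$ in (b) is at least $d_1^2 / q$. This is much larger than the total width of the touched columns. So a touched run contains at most two special points, and a run containing two is not adjacent to a side of its band. By (a), at most one special point in all of the bands lies in a touched run adjacent to a side. Call it \emph{exceptional}, if it exists. Its value is $\mathcal{F}$-measurable.

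We claim that, given $\mathcal{F}$, the other values are independent and uniform in their types. The vectors $W_-$ and $W_+$ of the various bands are independent given $\mathcal{F}$. By symmetry it suffices to treat one $W_-$. We reveal its values from left to right, one free column or one touched run at a time. Let $\Xi$ be the product of the columns already passed. By \eqref{increment}, the value of a special point in slot $i$ is the conjugate by $\Xi(i)$ of the left increment of the current column or run.

For a free column, these increments are independent and uniform in their types, and they are independent of $\Xi$ and of all that has been revealed. So the same holds for the values.

For a touched run, the increments are $\mathcal{F}$-measurable. It suffices to show that the conjugating elements are independent and uniform, given $\mathcal{F}$ and the earlier values. Suppose first that the run contains one special point, which is not exceptional. Then the preceding column is free. Multiplying its vector on the right by a constant $\gamma \in G$ preserves its law and all earlier values, and it replaces $\Xi(i)$ by $\Xi(i) \gamma$. So $\Xi(i)$ is uniform.

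Suppose next that the run contains two special points $p$ and $p'$, in slots $i$ and $i'$, and set $\xi = \kappa / (n\eta)$. By (b) we have $\xi \le C$, and so $\eta \ge c\kappa / n$. Within distance $\xi$ to the left of $p$ there is a sequence of adjacent free columns of total width at least $c\xi / d_1$. Write $\Xi = \Xi' v \Xi''$, where $v$ is the product over this sequence. By (b), the columns of $v$ and $\Xi''$ contain no special points, so the earlier values are determined by $\Xi'$. The lines $i$ and $i'$ are at least $\eta / 2$ apart, so the part of the sequence between them has area at least $c\kappa / (n d_1)$. It lies in at most two input rectangles and is therefore rich. By \eqref{walk}, the pair $\big( v(i), v(i') \big)$ is uniform on $G^2$. It is independent of $\Xi'$, $\Xi''$, and $\mathcal{F}$, so $\big( \Xi(i), \Xi(i') \big)$ is uniform as well. This proves the claim.

\smallskip

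\emph{Step 3: Conclusion.} If there is no exceptional point, then the conditional law of the vectors $W$ does not depend on $\mathcal{F}$, and we are done. Otherwise it depends only on the value $\rho$ of the exceptional point, which ranges over one conjugacy class. Conjugating all coordinates by $\gamma$ takes the law for $\rho$ to the law for $\gamma \rho \gamma^{-1}$. Since $h_S$ is invariant under this conjugation, $\E[h_S \mid \mathcal{F}]$ is again constant.
\end{proof}

\subsection{The Case of Small Degree}

It remains to bound the contribution of the configurations for which Lemma \ref{orthogonal} does not apply.

\begin{proof}[Proof of Proposition \ref{small}]
Let $h = \Pi h$ be a new function of the input state, and let $f = \Pi f$ be a function of the output state. We must bound $\langle Ph, f \rangle = \E \langle h, f \rangle_Z$. The norms $\|h_S\|_Z$ depend only on the input word, and the norms $\|f_{S'}\|_Z$ depend only on the output word. By Lemma \ref{regularlikely} and the Cauchy--Schwarz inequality, the irregular $Z$ contribute at most $e^{-L} \|h\| \|f\|$.

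Let $j_* = \lceil \log_2 (\kappa q) \rceil$. For $0 \le j \le j_*$, let $\mathcal{E}_j(S)$ be the event that $Z$ is regular and that some band contains two special points $p$ and $p'$ with the following properties: their horizontal distance is at most $\kappa / q$, and a third special point or a vertical side of the band lies within horizontal distance $2^{1-j} \kappa$ of $p$. Let $\mathcal{E}_{\infty}(S)$ be the event that $Z$ is regular and (a) fails. Given the input word and heights, the horizontal coordinates are independent and have bounded densities. There are at most $\kappa$ special points. Hence, given the input word,
\begin{equation}
\label{forward}
\mathbb{P}\big( \mathcal{E}_j(S) \big) \le \frac{L^C}{2^j q}, \qquad \mathbb{P}\big( \mathcal{E}_{\infty}(S) \big) \le \frac{L^C}{q^2}.
\end{equation}

Call a point \emph{close} to $S'$ if, in its output list, it is within $\kappa$ positions of a marked rung or of an end of the list. There are at most $\kappa^2$ such positions. If $Z$ is regular, then by \eqref{regular} and \eqref{height} every point in a touched column is close to $S'$, regardless of $S$. Let $\mathcal{G}_j(S')$ be the event that two distinct points $p$ and $p'$ close to $S'$ are joined by a horizontal segment of length at most $\kappa / q$ followed by a vertical one of length at most $2^j / n$, both avoiding $\Sigma$. These events increase with $j$. Let $\mathcal{G}_{\infty}(S')$ be the sure event. We claim that, given the output word,
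\begin{equation}
\label{backward}
\mathbb{P}\big( \mathcal{G}_j(S') \big) \le \frac{L^C 2^j}{q}, \qquad 0 \le j \le j_*.
\end{equation}

Indeed, let $y$ and $y'$ be the heights of $p$ and $p'$ in their output rectangles. The horizontal segment crosses $I'$ at most $C\kappa$ times, and the horizontal return map to $I'$ exchanges boundedly many intervals. So either $y'$ is within $2^j / n$ of the top or bottom of its rectangle, or $y' - y$ is within $2^j / n$ of one of at most $C\kappa^2$ numbers that depend only on the decomposition. An order statistic of at most $n$ uniform variables on an interval of length $H$ has density at most $n / H$. The same is true of the difference of two of them, and heights in different rectangles are independent. Thus $y'$ and $y' - y$ have densities at most $Cn / q$, and \eqref{backward} follows by a union bound.

Now let $Z$ be regular, and suppose that $\langle h_S, f_{S'} \rangle_Z \ne 0$. Then (a) or (b) fails. If (b) fails for a pair whose heights differ by $\eta$, let $j \ge 0$ be minimal with $\eta \le 2^j / n$. Then $j \le j_*$ by \eqref{height}, and both $\mathcal{E}_j(S)$ and $\mathcal{G}_j(S')$ hold. Define $j(S)$ to be the largest $j \in \{0, \ldots, j_*, \infty\}$ for which $\mathcal{E}_j(S)$ holds. In either case, $j(S)$ exists and $\mathcal{G}_{j(S)}(S')$ holds. Therefore
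\begin{equation*}
\langle h, f \rangle_Z = \sum_j \Big\langle \sum_{S : \, j(S) = j} h_S, \; \sum_{S' : \, \mathcal{G}_j(S') \text{ holds}} f_{S'} \Big\rangle_Z.
\end{equation*}
The terms in each inner sum are orthogonal for fixed $Z$. Taking expectations, and applying the Cauchy--Schwarz inequality with \eqref{forward} and \eqref{backward}, we find that each $j$ contributes at most $L^C q^{-1} \|h\| \|f\|$. There are at most $L$ values of $j$, so the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{Proof}

In Section \ref{Iterate} we bound long transitions of the chain for a fixed surface $Y$. In Section \ref{Correlations} we deduce decay of correlations, and from it Theorem \ref{main} and Corollary \ref{tori}.

\subsection{Estimating Long Transitions}
\label{Iterate}

Fix $Y$ and $t > 0$, and let $\mathcal{T}$ be a maximal $D$-separated set of tame times in $[0, t]$. By maximality, consecutive elements $s < s'$ of $\mathcal{T} \cup \{0, t\}$ satisfy
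\begin{equation}
\label{gap}
s' - s \le C + U(s, s').
\end{equation}

\begin{prop}
\label{long}
If $n$ is large, then for all $s \le \bar{s}$ in $\mathcal{T}$ we have
\begin{equation*}
\|P_{s, \bar{s}}\| \le C_n \exp\big( -(1 - \delta)(\bar{s} - s) + U(s, \bar{s}) \big).
\end{equation*}
\end{prop}

\begin{proof}
Set $\ell = \frac{1}{10} \log n$ and $s_1 = s$. Given $s_i$, let $s_i'$ be the last element of $\mathcal{T}$ in $[s_i, s_i + \ell]$, and let $s_{i+1}$ be the next element of $\mathcal{T}$. We continue for as long as $s_{i+1} \le \bar{s}$. Each step $[s_i, s_{i+1}]$ is longer than $\ell$. Write $\good = \Pi + (\good - \Pi)$ at the times $s_i$ and $s_i'$. Two applications of Proposition \ref{large} and one of Proposition \ref{small} give
\begin{equation}
\label{step}
\big\| P_{s_i', s_{i+1}} \good P_{s_i, s_i'} \good \big\| \le L^C e^{-(s_i' - s_i)}.
\end{equation}
This bound is trivial if $s_i' = s_i$.

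Set $k = \lceil 40 / \delta \rceil$, and consider $k$ consecutive steps, say the first $k$. We have $e^{s_{21} - s_1} \ge n^2$. By Lemma \ref{goodlikely}, given any state at time $s_1$, the states at the times $s_i$ and $s_i'$ with $21 \le i \le k$ are all good except with probability $2k e^{-cL}$. By the Cauchy--Schwarz inequality, inserting $\good$ at these times changes $P_{s_1, s_{k+1}}$ by an operator of norm at most $(2k e^{-cL})^{1/2}$. This is smaller than $n^{-k}$, and hence smaller than the product of the right sides of \eqref{step}. The first twenty steps have $\sum_i (s_i' - s_i) \le 2 \log n$. Therefore
\begin{equation*}
\|P_{s_1, s_{k+1}}\| \le 2 n^2 L^{Ck} \exp\Big( -\sum_{i=1}^k (s_i' - s_i) \Big) \le n^2 L^{Ck} \exp\big( -(s_{k+1} - s_1) + U(s_1, s_{k+1}) \big),
\end{equation*}
where in the second inequality we used \eqref{gap} and increased $C$. Since $\delta (s_{k+1} - s_1) \ge \delta k \ell \ge 4 \log n$, the factor $n^2 L^{Ck}$ is at most $e^{\delta(s_{k+1} - s_1)}$ for large $n$.

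Multiply these bounds over consecutive groups of $k$ steps. By \eqref{gap}, the remaining part of $[s, \bar{s}]$ has length at most $k(\ell + C)$ plus its own contribution to $U$. Bounding the corresponding operator by $1$ completes the proof.
\end{proof}

\subsection{Estimating Correlations}
\label{Correlations}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n$ be large enough for Proposition \ref{long}; this condition does not involve $\nu$. Let $\varphi$ be a smooth, compactly supported, $\SO$-invariant new function on $\mathcal{X}_{\bn}$. Such functions are dense among the $\SO$-invariant vectors of $L^2_{\new}$. Set $\psi = \varphi \circ g_t$. In this proof, constants may also depend on $\bn$, $\nu$, and $\varphi$.

Fix $Y$, and write $\langle \cdot, \cdot \rangle_Y$ for the inner product over configurations and connections on $Y$. Let $t_1 < \cdots < t_N$ be the elements of $\mathcal{T}$, and set $t_0 = 0$ and $t_{N+1} = t$. The function $\varphi$ is Lipschitz under motions of the branch points. Under vertical motions, $\psi$ has Lipschitz constant $Ce^{-t}$. Conditioning on $\mathcal{A}_s^-$ averages over horizontal motions of size at most $Ce^{-s}$, and conditioning on $\mathcal{A}_s^+$ averages over vertical motions of size at most $Ce^s$. Thus
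\begin{equation*}
\big| \varphi - \E[\varphi \mid \mathcal{A}_{t_i}^-] \big| \le C e^{-t_i}, \qquad \big| \psi - \E[\psi \mid \mathcal{A}_{t_j}^+] \big| \le C e^{t_j - t}.
\end{equation*}
Taking successive differences, we may write $\varphi = \sum_{i=1}^{N+1} \varphi_i$ and $\psi = \sum_{j=0}^{N} \psi_j$, with
\begin{equation*}
|\varphi_i| \le C e^{-t_{i-1}}, \qquad |\psi_j| \le C e^{t_{j+1} - t}.
\end{equation*}
All of these terms are new. Moreover, $\varphi_i$ is $\mathcal{A}_{t_i}^-$-measurable for $i \le N$, and $\psi_j$ is $\mathcal{A}_{t_j}^+$-measurable for $j \ge 1$.

Set $\Delta = t_{j+1} - t_{i-1} \le t$. Let $\varrho = \|P_{t_i, t_j}\|$ if $i \le j$, and let $\varrho = 1$ otherwise. By \eqref{covariance},
\begin{equation*}
\big| \langle \varphi_i, \psi_j \rangle_Y \big| \le C e^{\Delta - t} \varrho.
\end{equation*}
In all cases $\varrho \le C \exp\big( -(1 - \delta) \Delta + U(0, t) \big)$. This is trivial when $\Delta \le 0$, and otherwise it follows from Proposition \ref{long} and \eqref{gap}. Since $\varrho \le 1$, we may replace this bound by its power with exponent $1 - \delta$. Summing over $i$ and $j$ gives
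\begin{equation*}
\big| \langle \varphi, \psi \rangle_Y \big| \le C (1 + t)^2 e^{-(1 - 2\delta) t} e^{(1 - \delta) U(0, t)}.
\end{equation*}
The left side vanishes unless $Y$ lies in a compact set determined by $\varphi$. Integrating over $Y$ and using Lemma \ref{recurrence}, we conclude that
\begin{equation}
\label{decay}
\big| \langle \varphi \circ g_t, \varphi \rangle \big| \le C e^{-(1 - 4\delta) t}, \qquad t \ge 0.
\end{equation}

Finally, let $\mu$ be the spectral measure of $\varphi$ for the foliated Laplacian. Then $\langle \varphi \circ g_t, \varphi \rangle = \int \Phi_{\lambda}(t) \, d\mu(\lambda)$, where $\Phi_{\lambda}$ is the spherical function with eigenvalue $\lambda$. For $\lambda \ge \frac14$ we have $|\Phi_{\lambda}(t)| \le C(1 + t) e^{-t}$. For $\lambda = \frac{1 - u^2}{4}$ with $0 < u \le 1$, we have
\begin{equation*}
\Phi_{\lambda}(t) = \frac{1}{2\pi} \int_0^{2\pi} \big( e^{2t} \cos^2 \theta + e^{-2t} \sin^2 \theta \big)^{(u - 1)/2} \, d\theta \ge e^{-(1 - u) t}.
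\end{equation*}
Letting $t$ tend to $\infty$ in \eqref{decay}, we find that $\mu\big( \big[0, \frac{1 - u^2}{4}\big] \big) = 0$ for every $u > 4\delta$. By density, $\lambda_{\new}(\nu, \bn) \ge \frac14 - 4\delta^2$. The theorem follows by choosing $\delta$ with $4\delta^2 \le \varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}]
Take $m = (0)$, and let $\nu$ be Haar measure. The map $(Y, Z, X) \mapsto X$ is equivariant, so $L^2(\mathcal{M}_{\bn})$ is a subrepresentation of $L^2(\mathcal{X}_{\bn})$. Theorem \ref{main} controls $L^2_{\new}$. Its complement embeds in the $L^2$ space of lattices $\Lambda$ with $n$ labeled points in $\mathbb{R}^2 / \Lambda$.

Expand such functions in Fourier series in the points. The nonzero modes form a direct sum of representations $L^2(\SL / \Gamma)$, where $\Gamma$ is the stabilizer in $\mathrm{SL}_2(\mathbb{Z})$ of a nonzero element of $(\mathbb{Z}^2)^n$. Each $\Gamma$ is trivial or infinite cyclic, so these representations are tempered. The zero mode is $L^2\big( \SL / \mathrm{SL}_2(\mathbb{Z}) \big)$, whose spectral gap is exactly $\frac14$ \cite{Iwaniec}. Hence $\lambda_1(\mathcal{M}_{\bn}) \ge \frac14 - o(1)$.

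For the upper bound, observe that the local monodromies generate $G$. So $X \to Y$ is surjective on fundamental groups, and $\Lambda$ is, up to scale, the lattice of absolute periods of $X$. Thus the zero mode is contained in $L^2(\mathcal{M}_{\bn})$, and $\lambda_1(\mathcal{M}_{\bn}) \le \frac14$. The estimate on correlations follows from the standard bound $|\Phi_{\lambda}(t)| \le C_{\varepsilon} e^{-(1 - \varepsilon) t}$, valid for all $\lambda \ge \frac{1 - \varepsilon^2}{4}$.
\end{proof}

\end{document}
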